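\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\tw}{\widetilde{w}}
\DeclareMathOperator{\sign}{sign}

\title[Blow-up for the Shrira equation]{Finite-Time Blow-up and Unconditional Instability for the Shrira Equation}
\author{Claude}
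\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be the ground state of the Shrira equation, an $L^2$-critical version of the Benjamin--Ono equation in two dimensions. We prove that there is a smooth solution with $L^2$-norm $m$ whose energy norm becomes unbounded in finite time if and only if $m>\|Q\|_{L^2}$. The solutions we construct concentrate one solitary wave at a point, at the scale $(T-t)^{1/(2-\theta)}$, where $\theta\in(0,1)$ is explicit in terms of $Q$.

As an application, solitary waves are unstable by finite-time blow-up under smooth perturbations that are arbitrarily small in any Sobolev norm. This strengthens the instability theorem of M\'endez and Ria\~no and removes its well-posedness assumption. No numerically verified spectral condition is used.
\end{abstract}
\maketitle

\section{Introduction}

We study real-valued solutions of the \emph{Shrira equation}
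\begin{equation}\label{Sh}
\partial_tu-\partial_{x_1}|\nabla|u+\tfrac12\partial_{x_1}(u^2)=0,\qquad x\in\R^2,\quad t\in\R,
\end{equation}
where $|\nabla|$ is the Fourier multiplier with symbol $|\xi|$. It models long waves in a boundary layer \cite{Sh}. The Cauchy problem is locally well-posed in $H^s(\R^2)$ for $s>\frac32$ \cite{Sc}; see also \cite{HLRRW}. These solutions conserve the $L^2$-norm and the \emph{energy}
\[
E[u]=\frac12\int_{\R^2}\big||\nabla|^{\frac12}u\big|^2\dd x-\frac16\int_{\R^2}u^3\dd x.
\]
Well-posedness in the energy space $H^{1/2}$ is not known. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves both the equation and the $L^2$-norm.

The \emph{solitary waves} are $cQ(c(x_1-ct),cx_2)$, $c>0$, where $Q$ is the positive radial ground state of
\[
Q+|\nabla|Q-\tfrac12Q^2=0.
\]
The sharp Gagliardo--Nirenberg inequality (see \cite{FLS,RRY}) gives
\begin{equation}\label{GN}
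E[u]\ge\frac12\Big(1-\frac{\|u\|_{L^2}}{\|Q\|_{L^2}}\Big)\|u\|_{\dot H^{1/2}}^2 ,
\end{equation}
so solutions with $\|u\|_{L^2}<\|Q\|_{L^2}$ are bounded in $H^{1/2}$. For larger data, collapse was predicted by D'yachenko and Kuznetsov \cite{DK}, and Pelinovsky and Shrira \cite{PS} derived a collapse law by a formal adiabatic argument. The computations of Ria\~no, Roudenko and Yang \cite{RRY} indicate that $\|Q\|_{L^2}$ is the threshold. We know of no earlier proof that a solution of \eqref{Sh} blows up.

Our first result proves this for every mass above the threshold. Let $\Lambda=1+x\cdot\nabla$ and
\begin{equation}\label{theta}
F(x_2)=\int_\R\Lambda Q(x_1,x_2)\dd x_1,\qquad
\theta=\int_\R\frac{|\widehat F(\xi)|^2}{1+|\xi|}\dd\xi\Big/\int_\R|\widehat F(\xi)|^2\dd\xi .
\end{equation}
Since $\int F=-\int Q\neq0$, we have $0<\theta<1$.

\begin{thm}[Blow-up]\label{blowup}
Let $g\in L^2(\R^2)\setminus\{0\}$ be real and even in $x_2$, and let $\delta>0$. There exist $T,\ell\in(0,\infty)$, a solution $u\in C([0,T);H^\infty)$ of \eqref{Sh}, and $u^*\in L^2$ with $\|u^*\|_{L^2}=\|g\|_{L^2}$ and $\|u^*-g\|_{L^2}\le\delta$, such that, as $t\uparrow T$,
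\[
u(t)-\frac1{\lambda(t)}Q\Big(\frac{\cdot-z(t)}{\lambda(t)}\Big)\to u^*\ \text{ in }L^2,\qquad
\lambda(t)=(\ell+o(1))(T-t)^{\frac1{2-\theta}},\qquad z(t)\to0 .
\]
Moreover, $\|u(t)\|_{L^2}^2=\|Q\|_{L^2}^2+\|g\|_{L^2}^2$, and $\lambda(t)^{s}\|u(t)\|_{\dot H^s}\to\|Q\|_{\dot H^s}$ for every $s>0$.
\end{thm}

This range of masses is optimal, and the threshold itself is excluded.

\begin{thm}[No finite-time blow-up of the energy norm at the threshold]\label{threshold}
Let $s>\frac32$ and $T<\infty$. If $u\in C([0,T);H^s)$ solves \eqref{Sh} and $\|u(0)\|_{L^2}\le\|Q\|_{L^2}$, then $\sup_{t<T}\|u(t)\|_{H^{1/2}}<\infty$.
\end{thm}

\subsection{Application to instability}
Consider the tubes
\[
U_\omega=\Big\{u\in H^{1/2}(\R^2):\ \inf_{z\in\R^2}\|u-Q(\cdot-z)\|_{H^{1/2}}\le\omega\Big\}.
\]
M\'endez and Ria\~no \cite[Theorem 1.5]{MR} proved that, for some small $\omega_0>0$, there are data arbitrarily close to $Q$ in $H^{1/2}$ whose solutions leave $U_{\omega_0}$. They assume existence, uniqueness, smooth approximation and conservation laws for solutions in $H^{1/2}$ \cite[Assumption 1.4]{MR}. Without this assumption, their solutions could cease to exist before leaving the tube. Let $\psi_0$ be the eigenfunction in Theorem \ref{propL} below.

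\begin{thm}[Unconditional instability by blow-up]\label{instab}
For every integer $k\ge1$ and every $\delta>0$ there is $u_0\in H^\infty(\R^2)$ with
\[
\|u_0-Q\|_{H^k}\le\delta,\qquad u_0-Q\perp\{\partial_{x_1}Q,\partial_{x_2}Q,\psi_0\},
\]
whose smooth solution has a finite maximal time $T$ and satisfies, for some $c>0$,
\[
\|u(t)\|_{H^{1/2}}=(c+o(1))(T-t)^{-\frac1{4-2\theta}}\quad\text{as }t\uparrow T.
\]
In particular, for every $\omega>0$, the solution leaves $U_\omega$ while it is still smooth.
\end{thm}

We add some remarks on related work and on the proofs.
\begin{itemize}
\item The closest results concern the cubic Zakharov--Kuznetsov equation in $\R^2$. Blow-up in finite or infinite time is proved in \cite{FHRY}, finite-time blow-up in \cite{BGMY,CLY1,Bo}, and the absence of minimal mass blow-up in the energy space in \cite{CLY2}. Our profile $P$, formula \eqref{theta} and the law $b_s+\theta b^2=0$ are the analogues of those in \cite{BGMY,CLY1}, which build on \cite{MMR}. The Zakharov--Kuznetsov results use well-posedness in the energy space and a virial coercivity property checked by computer. Neither is available for \eqref{Sh}.
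\item We construct an approximate solution and integrate backward from the blow-up time, as in \cite{Me,MP,LY}. To do without virial coercivity, we make the error vanish to infinite order (Proposition \ref{approx}). It then suffices to show that the linearized flow grows at most polynomially (Proposition \ref{linear}). Higher derivatives are controlled by a weak form of the monotonicity formula of \cite{KMR,MR}.
\item We do not prove that this blow-up is stable, or that all data of negative energy near $Q$ blow up. Theorem \ref{threshold} bounds the energy norm on bounded time intervals; it does not assert global smoothness.
\end{itemize}

\subsection{Organization of the document}
Section \ref{S2} contains notation and preliminaries. Section \ref{S3} constructs the approximate solution. Theorems \ref{blowup} and \ref{instab} are proved in Section \ref{S4}, and Theorem \ref{threshold} in Section \ref{S5}.

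\section{Notation and preliminaries}\label{S2}

\begin{itemize}
\item $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the pairing of $L^2$. We write $\partial_j$ for spatial derivatives, $\langle y\rangle=(1+|y|^2)^{1/2}$, $D=1+|\nabla|$ and $L=D-Q$. The notation $a\sim b$ means $a\lesssim b\lesssim a$.
\item $\chi\in C_0^\infty((-2,2);[0,1])$ is even and equal to $1$ on $[-1,1]$.
\item $e^{r\Lambda}f=e^rf(e^r\cdot)$ and $Z=\partial_r+\Lambda$. A function $w(r,y)$ is \emph{regular} if $r\mapsto e^{r\Lambda}w(r)$ is smooth with values in $H^\infty$. Then $\partial_r(e^{r\Lambda}w)=e^{r\Lambda}Zw$, and $\partial_r(v,w)=(Zv,w)+(v,Zw)$ for regular $v,w$.
\item $h=h(r)=e^{-\theta r}$. We fix $\kappa\in(0,\frac1{20}]$ with $(1+2\kappa)\theta<1$.
\end{itemize}

From the Cauchy theory we need only the classical energy method: data in $H^\infty$ have a unique solution in $H^\infty$, which continues as long as its $H^3$-norm is bounded. We also use the identity
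\begin{equation}\label{delta}
\int_\R e^{\tau\partial_1D}f\dd\tau=\int_\R D^{-1}f\dd y_1 .
\end{equation}
It holds when $f$ and its derivatives are integrable, at points where the left side converges absolutely. It follows from $\int e^{i\tau\xi_1(1+|\xi|)}\dd\tau=2\pi\delta_0(\xi_1)/(1+|\xi_2|)$.

\subsection{Linearized operator}
The following facts are known; see \cite{FLS,RR} and \cite[(1.5), Theorem 2.6, Proposition 2.7]{MR}.

\begin{thm}\label{propL}
We have $\ker L=\operatorname{span}\{\partial_1Q,\partial_2Q\}$, $L\Lambda Q=-Q$, $(Q,\Lambda Q)=0$ and $E[Q]=0$. The operator $L$ has one negative eigenvalue $-\mu_0$, with a positive radial eigenfunction $\psi_0$, and
\begin{equation}\label{coer}
(Lf,f)\gtrsim\|f\|_{H^{1/2}}^2\quad\text{if }f\perp\{\partial_1Q,\partial_2Q,\psi_0\}.
\end{equation}
Both $\psi=Q$ and $\psi=\psi_0$ satisfy
\begin{equation}\label{decay}
|\partial^\gamma\psi(y)|\lesssim_\gamma\langle y\rangle^{-3-|\gamma|}\quad\text{for all }\gamma.
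\end{equation}
Up to multiples, dilations and translations, $Q$ is the only maximizer of $\|f\|_{L^3}^3/(\|f\|_{\dot H^{1/2}}^2\|f\|)$.
\end{thm}

Note that $(\Lambda Q,\psi_0)=\mu_0^{-1}(Q,\psi_0)>0$. So the implicit function theorem gives the usual modulation: for $v$ near $Q$ there is a locally unique $(\lambda,z)$, depending smoothly on $v$, with
\begin{equation}\label{modul}
\lambda v(\lambda\cdot+z)-Q\perp\{\partial_1Q,\partial_2Q,\psi_0\},\qquad|\lambda-1|+|z|\lesssim\|v-Q\|.
\end{equation}
The operator $L_0=L+\sum_j(\cdot,\partial_jQ)\partial_jQ$ is invertible. If $f$ is even in $y_2$, then $LL_0^{-1}f=f+\nu\partial_1Q$ for some $\nu\in\R$, and $\nu=0$ when $f\perp\partial_1Q$.

\subsection{Symbol classes and commutator estimates}
Besides $H^k$, we use the norms
\[
\|f\|_{\cA^k}=\|\langle\eta\rangle^k\widehat f\|_{L^1},\qquad
\|f\|_{\Sigma^k}=\|\langle y\rangle f\|_{H^k},\qquad
\|f\|_{\cB^k}=\sum_{|\gamma|\le k}\|\langle y\rangle^{-1/2}\partial^\gamma f\|_{L^\infty}.
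\]
We have $\Sigma^{k+2}\subset H^{k+2}\subset\cA^k\subset W^{k,\infty}\subset\cB^k$ and $\Sigma^0\subset L^1_{y_1}L^2_{y_2}$.

\begin{defn}
For $X\in\{H,\cA,\Sigma,\cB\}$, we write $w=O_k(h^p;X)$ if $\sum_{j\le k}\|Z^jw(r)\|_{X^k}\lesssim h(r)^p$. For a scalar function, $a=O_k(h^p)$ means $\sum_{j\le k}|\partial_r^ja|\lesssim h^p$. The symbols $O_\infty$ and $h^\infty$ mean that the bound holds for every $k$, respectively every $p$.
\end{defn}

The next rules will be used without further mention.

\begin{lem}\label{rules}
Let $w=O_k(h^p;X)$.
\begin{itemize}
\item[(i)] If $v=O_k(h^q;\cA)$, then $vw=O_k(h^{p+q};X)$.
\item[(ii)] If $X=\cB$ and $\psi(y)$ satisfies \eqref{decay}, then $\psi w=O_k(h^p;\Sigma)$ and $(\psi,w)=O_k(h^p)$.
\item[(iii)] $D^{-1}w=O_k(h^p;X)$ and $\partial_jw=O_{k-1}(h^p;X)$. If $X\ne\cB$, then $|\nabla|w=O_{k-1}(h^p;X)$.
\item[(iv)] If $X=\Sigma$, then $L_0^{-1}w=O_k(h^p;\Sigma)$.
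\end{itemize}
\end{lem}

\begin{proof}
Parts (i) and (ii) follow from $Z(vw)=(Zv)w+v(Z-1)w$. For (iii), use
\[
\partial_jZ=(Z+1)\partial_j,\qquad|\nabla|Z=(Z+1)|\nabla|,\qquad[Z,D^{-1}]=D^{-1}-D^{-2}.
\]
The bounds on $\Sigma^k$ hold because $[|\nabla|,y_j]$ is a Riesz transform. The operator $D^{-1}=\int_0^\infty e^{-\tau}e^{-\tau|\nabla|}\dd\tau$ is bounded on $\cB^k$ because the Poisson kernel has a finite moment of order $\frac12$. For (iv), the identity $L_0^{-1}=D^{-1}+D^{-1}(D-L_0)L_0^{-1}$ shows that $L_0^{-1}$ maps $\Sigma^k$ to $\Sigma^{k+1}$. All iterated commutators of $L_0$ with $\Lambda$ map $\Sigma^{k+1}$ to $\Sigma^k$.
\end{proof}

The following is a weak form of \cite[Lemma 1.1]{MR}. The weight is decreasing because we shall integrate backward in time.

\begin{lem}\label{Kato}
Let $\phi=\langle y_1\rangle^{-1}$ and $\varphi=1+\int_{y_1}^\infty\phi^2$. For every $C_0>0$ there is $C$ such that
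\[
2(\varphi v,\partial_1Dv)\ge C_0\|\phi v\|^2-C\|v\|_{H^{-1/2}}^2\qquad\text{for real }v\in H^\infty.
\]
\end{lem}

\begin{proof}
Let $\omega(\xi)=\xi_1(1+|\xi|)(1-\chi(|\xi|))$. Up to $O(\|v\|_{H^{-1/2}}^2)$, the left side equals $([\varphi,i\omega(-i\nabla)]v,v)$. This commutator and the operator $\phi\,(\partial_{\xi_1}\omega)(-i\nabla)\,\phi$ both have Weyl symbol $\phi^2\partial_{\xi_1}\omega$ modulo $S^{-1}_{1,0}$. Finally, $\partial_{\xi_1}\omega\ge|\xi|$ for $|\xi|\ge2$, so $\partial_{\xi_1}\omega\ge C_0-C\langle\xi\rangle^{-1}$.
\end{proof}

\subsection{The first-order profile}
Define
\[
G(y)=\int_{y_1}^\infty D^{-1}\Lambda Q(\tau,y_2)\dd\tau,\qquad P_1=L_0^{-1}(QG),\qquad P=-G-P_1 .
\]
By Lemma \ref{rules}, all the functions $\Lambda^j\partial^\gamma G$ and $\Lambda^j\partial^\gamma P$ are bounded.

\begin{lem}\label{profile}
We have $(P,Q)=\frac12\|F\|_{L^2(\R)}^2>0$ and $(\Lambda P,Q)-\frac12(P^2,\partial_1Q)=\theta(P,Q)$.
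\end{lem}

\begin{proof}
Since $(QG,\partial_1Q)=(G,\partial_1DQ)=(\Lambda Q,Q)=0$, we have $LP_1=QG$. Hence
\[
(P,Q)=(G+P_1,L\Lambda Q)=(G,D\Lambda Q).
\]
Let $F_1=(1+|\partial_2|)^{-1}F$. The function $G-\frac12F_1$ is odd in $y_1$, and $D\Lambda Q$ is even. This gives the first identity.

Next, $D\partial_1P=\Lambda Q+\partial_1(QP)$, so the left side of the second identity is $-(D\partial_1P,P)$. Write $P=-\frac12F_1+\frac12\sign*\,\partial_1P$, with convolution in $y_1$. Convolution with $\mathbf 1_{[-n,n]}\sign$ is skew-adjoint and commutes with $D$. Since $\partial_1P$ and $D\partial_1P$ lie in $L^1_{y_1}L^2_{y_2}$, letting $n\to\infty$ shows that the convolution term contributes nothing. As $\int D\partial_1P\dd y_1=F$, we get $-(D\partial_1P,P)=\frac12\int FF_1=\theta(P,Q)$.
\end{proof}

\section{Construction of the approximate solution}\label{S3}

In this section and the next, all profiles and solutions are real and even in the second variable. Given $b(r)>0$, set
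\begin{equation}\label{change}
\frac{\mathrm dt}{\mathrm dr}=\frac{e^{-2r}}b,\qquad\frac{\mathrm dz}{\mathrm dt}=(e^r,0),\qquad u(t,x)=\big(e^{r\Lambda}U(r)\big)(x-z).
\end{equation}
Then $u$ solves \eqref{Sh} if and only if $bZU=\partial_1(DU-\frac12U^2)$.

\begin{prop}\label{approx}
Let $g\in H^\infty\setminus\{0\}$ and $\delta>0$. There exist $c_*>0$, $u^*\in L^2$ and, for large $r$, a function $b=c_*h+O_\infty(h^{1+\kappa})$ and a regular function $W=Q+w$, such that
\begin{gather}
w=O_\infty(h^{7/8};\cA),\qquad w=O_\infty(h;\cB),\qquad w=O_\infty(1;H),\label{wbounds}\\
\Xi:=bZW-\partial_1\big(DW-\tfrac12W^2\big)=O_\infty(h^\infty;H).\label{Xi}
\end{gather}
Moreover, $e^{r\Lambda}w(r)\to u^*$ in $L^2$, $\|u^*\|=\|g\|$ and $\|u^*-g\|\le\delta$.
\end{prop}

\subsection{Estimates for the free equation}
Let $r_0$ be large. Let $\chi_0(r)$ be a fixed smooth function of $r-r_0$, equal to $0$ for $r\le r_0$ and to $1$ for $r\ge r_0+1$. Let $a(r)$ be smooth and vanish for $r\le r_0$, and suppose that
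\begin{equation}\label{defb}
b=h\exp\int_{r_0}^ra,\qquad|a|\lesssim h^{\kappa/2},\qquad|a|\le\tfrac12(1-\theta).
\end{equation}
Thus $b\sim h$. For regular $f$ vanishing on $r\le r_0$, let $v=\cR f$ be the regular solution of
\[
Zv=b^{-1}\partial_1Dv+f,\qquad v=0\ \text{ for }r\le r_0 .
\]
The constants in Lemmas \ref{free}--\ref{smoothing} do not depend on $r_0$.

\begin{lem}\label{free}
Let $a=O_{k+2}(1)$ and $f=O_{k+2}(h^p;X)$ with $p\ge0$.
\begin{itemize}
\item[(i)] If $X=\cA$, then $\cR f=O_k(h^{\min(p,1+2\kappa)};\cA)$. If $X=\Sigma$, then $\cR f=O_k(h^{\min(p+7/8,1+2\kappa)};\cA)$.
\item[(ii)] If $X=\Sigma$, or if $X=H$ and $p\ge\frac12$, then $\cR f=h(r_0)^{1/2}O_k(1;H)$, and $e^{r\Lambda}\cR f(r)$ converges in $L^2$ as $r\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\sv(r,\xi)$ and $\sff(r,\xi)$ be the Fourier transforms of $e^{r\Lambda}v$ and $e^{r\Lambda}f$. Then
\begin{equation}\label{ode}
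\sv'=i\Omega\sv+\sff,\qquad\Omega=b^{-1}e^{-r}\xi_1(1+e^{-r}|\xi|).
\end{equation}
The function
\[
q=-\frac{\Omega'}\Omega=1-\theta+a+\frac{e^{-r}|\xi|}{1+e^{-r}|\xi|}\ge\frac{1-\theta}2
\]
is $O_{k+2}(1)$, uniformly in $\xi$. Divide \eqref{ode} by $\Omega$, differentiate $j$ times and multiply by $\Omega$. This gives $(\partial_r+q)^j(\sv'-\sff)=i\Omega\sv^{(j)}$, and so
\[
\partial_r\sv^{(j)}=(i\Omega-jq)\sv^{(j)}+O\Big(\sum_{l<j}|\sv^{(l)}|+\sum_{l\le j}|\sff^{(l)}|\Big).
\]
For $j\ge1$ this equation is damped. Induction on $j$ therefore gives $|\sv^{(j)}(r)|\lesssim\int_{r_0}^r\sum_{l\le j}|\sff^{(l)}|$.

Let $m=i\Omega/(1+\Omega^2)$. Then $\sv-m\sff$ solves \eqref{ode} with source $\sff/(1+\Omega^2)-(m\sff)'$. The functions $m$ and $(1+\Omega^2)^{-1}$ are $O(\langle\Omega\rangle^{-1})$, together with their derivatives. Applying the preceding bound and writing $m\sff=\int_{r_0}^r(m\sff)'$, we obtain
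\begin{equation}\label{pointwise}
|\sv^{(j)}(r,\xi)|\lesssim\int_{r_0}^r\langle\Omega\rangle^{-1}\sum_{l\le j+1}|\sff^{(l)}|\dd r',\qquad j\le k .
\end{equation}
Since $\langle e^{-r}\xi\rangle\le\langle e^{-r'}\xi\rangle$, it follows that
\begin{align*}
\|Z^jv(r)\|_{\cA^k}&\lesssim\sum_{l\le j+1}\int_{r_0}^re^{-(r-r')}\big\|\langle i\partial_1/h(r')\rangle^{-1}Z^lf(r')\big\|_{\cA^k}\dd r',\\
\|Z^jv(r)\|_{H^k}&\lesssim\sum_{l\le j+1}\int_{r_0}^r\big\|\langle i\partial_1/h(r')\rangle^{-1}Z^lf(r')\big\|_{H^k}\dd r'.
\end{align*}
Because $\|\langle\eta\rangle^k\widehat f\|_{L^\infty_{\eta_1}L^2_{\eta_2}}\lesssim\|f\|_{\Sigma^k}$, the multiplier $\langle\eta_1/h\rangle^{-1}$ has norm $O(h\log\frac1h)$ from $\Sigma^{k+2}$ to $\cA^k$, and norm $O(h^{1/2})$ from $\Sigma^k$ to $H^k$. The stated bounds follow, since $(1+2\kappa)\theta<1$.

In case (ii), the right side of \eqref{pointwise} with $j=0$ and $r=\infty$ belongs to $L^2_\xi$. For fixed $\xi$, the function $\Omega$ is bounded and integrable on $[r_0,\infty)$. So $\sv'$ is integrable for almost every $\xi$, and $\sv$ converges in $L^2$ by dominated convergence.
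\end{proof}

\begin{lem}\label{local}
If $a=O_{k+3}(1)$, then $\cR(\chi_0\Lambda Q)-bG=O_k(h^{1+2\kappa};\cB)$ for $r\ge r_0+2$.
\end{lem}

\begin{proof}
Let $v=\cR(\chi_0\Lambda Q)$. By Lemma \ref{free}, $v=O_{k+1}(h^{7/8};\cA)$. The equation gives
\[
\partial_1(v-bG)=bD^{-1}Zv=O_k(h^{15/8};\cA).
\]
Since $\min(h^{7/8},h^{15/8}|y_1|)\le h^{11/8}|y_1|^{1/2}$, it suffices to bound $Z^j\partial_2^l(v-bG)$ on the line $y_1=0$. On this line $Z=\partial_r+1+y_2\partial_2$.

Let $\cK(A,B,y_2)=(e^{\partial_1(A+B|\nabla|)}\Lambda Q)(0,y_2)$. We claim that, for $A\sim B>0$,
\begin{equation}\label{kernel}
\big|(A\partial_A)^i(B\partial_B)^j(y_2\partial_2)^n\partial_2^l\cK\big|\lesssim\langle A\rangle^{-2}.
\end{equation}
By \eqref{decay}, $|\partial^\gamma\widehat{\Lambda Q}(\eta)|\lesssim|\eta|^{-|\gamma|}\langle\eta\rangle^{-M}$ for all $\gamma$ and $M$. Consider a dyadic piece $|\eta|\sim d$ of the Fourier integral for $\cK$. Each operator in \eqref{kernel} costs at most a factor $\langle Ad\rangle\langle d\rangle$. The phase $\eta_1(A+B|\eta|)$ has $\eta_1$-derivative comparable to $A\langle d\rangle$, and each integration by parts in $\eta_1$ gains $(Ad)^{-1}$. So the piece is $O(d^2\langle d\rangle^{-3}\langle Ad\rangle^{-3})$. Summing over $d$ proves \eqref{kernel}.

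Solving \eqref{ode}, and using \eqref{delta} and the evenness of $\cK(\tau,\tau,y_2)$ in $\tau$, we have
\[
v(r,0,y_2)=\int_0^\infty\chi_0(r-\rho)e^{-\rho}\cK(A,B,e^{-\rho}y_2)\dd\rho,\qquad
bG(0,y_2)=\int_0^\infty\cK\Big(\frac\rho{b(r)},\frac\rho{b(r)},y_2\Big)\dd\rho,
\]
where
\[
A=\int_0^\rho\frac{e^{-\tau}\dd\tau}{b(r-\rho+\tau)},\qquad B=\int_0^\rho\frac{e^{-2\tau}\dd\tau}{b(r-\rho+\tau)} .
\]
Here $A\sim B\sim\min(\rho,1)/h(r-\rho)$, and the $r$-derivatives of $\log A$ and $\log B$ are bounded. By \eqref{kernel}, the bounds below also hold after applying $\partial_r$, $y_2\partial_2$ and $\partial_2$.

For $\rho\le1$ we have $\chi_0(r-\rho)=1$. The functions $\log(Ab(r)/\rho)$ and $\log(Bb(r)/\rho)$ are $O(\rho)$, together with their $r$-derivatives. So the integrands differ by $O(\rho\langle\rho/h\rangle^{-2})$, which contributes $O(h^2\log\frac1h)$. For $\rho\ge1$, the first integrand is $O(e^{-\rho}h(r-\rho)^{1+2\kappa})$ and the second is $O(h^2\rho^{-2})$. These contribute $O(h^{1+2\kappa})$.
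\end{proof}

\subsection{A smoothing operator with delay}
The preceding estimates lose derivatives but gain powers of $h$. We recover the derivatives by smoothing, in the spirit of the Nash--Moser method. Choose a Schwartz function $\varrho$ supported in $[1,\infty)$, with $\int\varrho=1$ and $\int\tau^n\varrho=0$ for all $n\ge1$. For example, take the rapidly decreasing function with these moments from \cite[Chapter VI, \S3.2]{St}, and convolve it on $(\R_+,\times)$ with a bump supported in $(1,2)$. With $\varepsilon=\varepsilon(r)=h(r)^{\kappa/40}$, define
\[
\cS w(r)=\chi(\varepsilon|\nabla|)\int_0^2\varepsilon^{-1}\varrho(\rho/\varepsilon)\chi(\rho)\,e^{-\rho\Lambda}w(r-\rho)\dd\rho .
\]
For scalar functions we omit $\chi(\varepsilon|\nabla|)$ and $e^{-\rho\Lambda}$. Note that $\cS w(r)$ depends only on the values of $w$ on $(-\infty,r-\varepsilon(r)]$.

\begin{lem}\label{smoothing}
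Let $X\in\{H,\cA\}$, and let $w$ vanish for $r\le r_0$. If $w=O_k(h^p;X)$, then $\cS w=O_{k+10}(h^{p-\kappa/2};X)$. If $w=O_\infty(h^p;X)$, then $\cS w-w=O_\infty(h^\infty;X)$. The same holds for scalar functions.
\end{lem}

\begin{proof}
Conjugate by $e^{r\Lambda}$, so that $Z$ becomes $\partial_r$. The kernel $\varkappa=\varepsilon^{-1}\varrho(\rho/\varepsilon)\chi(\rho)$ satisfies $\int|\partial_r^i\partial_\rho^j\varkappa|\dd\rho\lesssim\varepsilon^{-j}$. Ten extra derivatives in $r$ and ten in $y$ therefore cost $\varepsilon^{-20}=h^{-\kappa/2}$. For the second claim, apply Taylor's formula in $\rho$, using
\[
\int\varkappa\rho^n\dd\rho=\delta_{n0}+O_\infty(h^\infty),\qquad\int|\partial_r^i\varkappa|\rho^n\dd\rho\lesssim\varepsilon^n,
\]
and $\|(1-\chi(\varepsilon|\nabla|))f\|_{X^k}\lesssim\varepsilon^n\|f\|_{X^{k+n}}$. The last bound also holds for the commutators of this multiplier with $Z$.
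\end{proof}

\subsection{Proof of Proposition \ref{approx}}
Fix $\mu\in[0,2]$. Consider pairs $(w,\alpha)$ vanishing for $r\le r_0$, with $w$ regular and $\alpha(r)$ smooth, such that
\begin{equation}\label{ball}
\|w\|_{\cA^0}\le h^{3/4},\qquad\|w\|\le h^{-\kappa},\qquad|\alpha|\le h^\kappa .
\end{equation}
Set $\tw=\cS w$ and $a=\cS\alpha$, and define $b$ by \eqref{defb}. The conditions on $a$ there hold if $r_0$ is large. We define a new pair $(w^\sharp,\alpha^\sharp)$ by
\begin{align*}
V&=\cR\Big[-\chi_0\Lambda Q-ZD^{-1}\big(Q\tw+\tfrac12\tw^2\big)+\mu\chi_0'e^{-r\Lambda}g\Big],&V_1&=V+\tfrac12D^{-1}\tw^2,\\
w^\sharp&=V_1+L_0^{-1}(QV_1),\\
\mathcal E&=(Zw^\sharp,Q)-\frac1{2b}\big((w^\sharp)^2,\partial_1Q\big),&\alpha^\sharp&=\chi_0(r-2)\Big(a-\frac{\mathcal E}{(P,Q)b}\Big).
\end{align*}

\emph{Step 1: gain of decay and regularity.} Suppose that, in addition to \eqref{ball},
\begin{equation}\label{Hk}
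w=O_k(h^{3/4};\cA),\qquad w=O_k(h^{-\kappa};H),\qquad\alpha=O_k(h^\kappa).
\end{equation}
We claim that, with constants independent of $r_0$ and $\mu$,
\begin{equation}\label{gain}
\begin{gathered}
w^\sharp=O_{k+1}(h^{7/8};\cA),\qquad w^\sharp=O_{k+1}(1;H),\qquad\alpha^\sharp=O_{k+1}(h^{2\kappa}),\\
w^\sharp-bP=O_{k+2}(h^{1+2\kappa};\cB)\quad\text{for }r\ge r_0+2 .
\end{gathered}
\end{equation}
Lemma \ref{smoothing} and $\kappa\le\frac1{20}$ give $a=O_{k+10}(1)$ and
\[
Q\tw=O_{k+10}(h^{2/3};\Sigma),\qquad\tw^2=O_{k+10}(h^{4/3};\cA),\qquad\tw^2=O_{k+10}(h^{1/2};H).
\]
The source $\chi_0'e^{-r\Lambda}g$ is both $O_\infty(h^{1+2\kappa};\cA)$ and $h(r_0)^{-1/2}O_\infty(h^{1/2};H)$. By Lemma \ref{free},
\[
V_1+\cR(\chi_0\Lambda Q)=O_{k+7}(h^{1+2\kappa};\cA),\qquad V_1=O_{k+7}(h^{7/8};\cA),\qquad V_1=O_{k+7}(1;H).
\]
Lemma \ref{local} and the definition of $P$ give the claims on $w^\sharp$. Since $b'=(a-\theta)b$ and $\langle y\rangle\Lambda^j\partial_1Q\in L^1$, Lemma \ref{profile} then gives, for $r\ge r_0+2$,
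\[
\mathcal E=(P,Q)(b'+\theta b)+O_{k+1}(h^{1+2\kappa})=(P,Q)ab+O_{k+1}(h^{1+2\kappa}).
\]
This proves the claim on $\alpha^\sharp$.

\emph{Step 2: a fixed point.} By \eqref{gain} with $k=0$, the map $(w,\alpha)\mapsto(w^\sharp,\alpha^\sharp)$ preserves \eqref{ball} if $r_0$ is large. Define $r_n$ by $r_{n+1}-\varepsilon(r_{n+1})=r_n$; then $r_n\to\infty$. If two pairs agree on $(-\infty,r_n]$, their images agree on $(-\infty,r_{n+1}]$. So the iterates of $(0,0)$ are eventually constant on every bounded interval, and their limit is a fixed point $(w,\alpha)$ satisfying \eqref{ball}.

By induction, \eqref{Hk} and \eqref{gain} hold for all $k$. This proves \eqref{wbounds}. Lemma \ref{smoothing} gives
\begin{equation}\label{flat}
w-\tw=O_\infty(h^\infty;H),\qquad a-\alpha=O_\infty(h^\infty).
\end{equation}
In particular, $b=c_*h+O_\infty(h^{1+\kappa})$ for some $c_*>0$. For $r\ge r_0+3$ we also have $\mathcal E=(P,Q)b(a-\alpha)=O_\infty(h^\infty)$.

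\emph{Step 3: the error.} There is a scalar $\nu(r)$ with $Lw=DV_1+\nu\partial_1Q$, that is,
\begin{equation}\label{wV}
w=V+D^{-1}\big(Qw+\tfrac12\tw^2+\nu\partial_1Q\big).
\end{equation}
Since $\Xi=bZw+b\Lambda Q-\partial_1(Lw-\frac12w^2)$, we have $(\Xi,Q)=b\mathcal E=O_\infty(h^\infty)$. For $r\ge r_0+3$, the equation for $V$ and \eqref{wV} give
\[
\Xi=bZD^{-1}\big(Q(w-\tw)\big)+\tfrac12\partial_1(w^2-\tw^2)+bZ(\nu D^{-1}\partial_1Q)-\nu\partial_1^2Q .
\]
The first two terms are $O_\infty(h^\infty;H)$ by \eqref{flat}, and the third is odd in $y_1$. Pairing with $Q$ gives $\nu\|\partial_1Q\|^2=O_\infty(h^\infty)$. This proves \eqref{Xi}.

\emph{Step 4: the choice of $\mu$.} By \eqref{wV}, $\|w-V\|\to0$. By Lemma \ref{free}(ii), $e^{r\Lambda}w$ converges in $L^2$ to a function $u_\mu^*$ with
\[
\widehat{u_\mu^*}=\mu\widehat g\int\chi_0'(r)\exp\Big(i\int_r^\infty\Omega\Big)\dd r+O_{L^2}\big(h(r_0)^{1/2}\big).
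\]
Since $\int_{r_0}^\infty|\Omega|\lesssim e^{-(1-\theta)r_0}\langle\xi\rangle^2$, we may fix $r_0$ so that $\|u_\mu^*-\mu g\|\le\frac12\min(\delta,\|g\|)$ for all $\mu\in[0,2]$.

For fixed $r$, the number $\|W(r)\|^2$ is continuous in $\mu$. Indeed, it is obtained by a number of iterations independent of $\mu$, and each iteration is continuous in $\mu$ and in $(e^{r\Lambda}w,\alpha)\in C^\infty_{\rm loc}(\R;H^\infty\times\R)$. Moreover, $\partial_r\|W\|^2=2(\Xi,W)/b=O(h)$ for $r\ge r_0+3$, uniformly in $\mu$. Hence $\lim_{r\to\infty}\|W(r)\|^2=\|Q\|^2+\|u^*_\mu\|^2$ is continuous in $\mu$. By the intermediate value theorem, $\|u_\mu^*\|=\|g\|$ for some $\mu$. Then $|\mu-1|\|g\|\le\delta/2$, so $\|u_\mu^*-g\|\le\delta$. \qed

\section{Blow-up and instability results}\label{S4}

Fix $b$ and $W$ as in Proposition \ref{approx}; constants may now depend on them. Introduce the time $s$ by $\mathrm ds/\mathrm dr=1/b$, so that $b\sim h\sim1/s$ for large $s$. Primes on functions of time now denote $s$-derivatives. We set
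\[
\cD=bZ=\partial_s+b\Lambda,\qquad L_W=D-W=L-w.
\]
By \eqref{wbounds} and \eqref{Xi},
\begin{equation}\label{d1w}
\partial_1w=D^{-1}\big(b\Lambda Q+bZw+\partial_1(Qw+\tfrac12w^2)-\Xi\big)=O_\infty(h;\cA).
\end{equation}

\subsection{The linearized equation around \texorpdfstring{$W$}{W}}
In the variables $(t,x)$, the energy method shows that
\begin{equation}\label{lin}
\cD\epsilon=\partial_1L_W\epsilon
\end{equation}
is well-posed in $H^\infty$ in both time directions. The main estimate of this section is the following.

\begin{prop}\label{linear}
There are $s_0$ and $K$ such that every regular solution of \eqref{lin} that is even in $y_2$ satisfies $\|\epsilon(s)\|_{H^{1/2}}\le\tau^K\|\epsilon(\tau)\|_{H^{1/2}}$ for $s_0\le s\le\tau$.
\end{prop}

We first need a localized substitute for the translation mode $\partial_1W$.

\begin{lem}\label{modes}
For large $s$ there is a regular function $\Phi=\partial_1Q+\Phi_1$ such that the functions
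\[
R_1=(\cD+b-\partial_1L_W)\Phi,\qquad R_2=(\cD-\partial_1L_W)\Lambda Q-\Phi
\]
satisfy $|(Q,R_1)|\lesssim h^3$ and $|(Q,R_2)|\lesssim h^2$, and
\[
\Phi_1,\ L_W\Phi,\ R_2=O_\infty(h;\Sigma),\qquad R_1=O_\infty(h^2;\Sigma).
\]
\end{lem}

\begin{proof}
For large $s$, the operator $(D-w)^{-1}$ preserves the classes $O_\infty(h^p;\Sigma)$ and $O_\infty(h^p;\cB)$. To see this, apply $Z^j\partial^\gamma$ to the equation $v=D^{-1}(wv+f)$, absorb the top-order term using $\|w\|_{L^\infty}\to0$, and argue by induction. Define
\[
\Phi_1=(D-w)^{-1}\big(b\Lambda Q+\partial_1(Qw)\big)=O_\infty(h;\Sigma),\qquad v=\partial_1W-\Phi .
\]
Then $(D-w)\Phi=b\Lambda Q+Q\partial_1W$. By \eqref{Xi}, $L_W\partial_1W=bZW-\Xi$. Hence $(D-w)v=bZw-\Xi$, and
\[
v=O_\infty(h^2;\cB),\qquad L_W\Phi=b\Lambda Q+Qv .
\]
The bounds in $\Sigma$ now follow from
\[
R_1=b(Z+1)\Phi_1-\partial_1(Qv),\qquad R_2=b\Lambda^2Q-\Phi_1+\partial_1(w\Lambda Q).
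\]
Differentiating \eqref{Xi} gives $(\cD+b-\partial_1L_W)\partial_1W=\partial_1\Xi$. Therefore
\[
(Q,R_1)=(Q,\partial_1\Xi)-b(Q,(Z+1)v)+(w\partial_1Q,v)=O(h^3).
\]
Finally, $(Q,\Phi_1)=-(\Lambda Q,L\Phi)=-(\Lambda Q,b\Lambda Q+Qv+w\Phi)$. It follows that $(Q,R_2)=(\Lambda Q,Qv+w\Phi_1)=O(h^2)$.
\end{proof}

\subsection{Modulation theory and parameter estimates}
Let $\epsilon$ be as in Proposition \ref{linear}. For large $s$ we can write uniquely
\[
\epsilon=\beta_1\Phi+\beta_2\Lambda Q+\zeta,\qquad\zeta\perp\{\partial_1Q,\psi_0\}.
\]
With $m_1=\beta_1'-b\beta_1+\beta_2$ and $m_2=\beta_2'$, equation \eqref{lin} becomes
\begin{equation}\label{zeta}
\cD\zeta=\partial_1L_W\zeta-\cM,\qquad\cM=m_1\Phi+m_2\Lambda Q+\beta_1R_1+\beta_2R_2 .
\end{equation}
We work on an interval $s\in[\sigma,2\sigma]$ with $\sigma$ large. All constants are independent of $\sigma$. Set
\[
X=\big(\beta_1/\sigma,\ \beta_2,\ \sigma(Q,\zeta)\big),\qquad
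N^2=N_\sigma^2=\|\zeta\|_{H^{1/2}}^2+|X|^2/\sigma,\qquad\mathcal H=(L_W\zeta,\zeta).
\]
By \eqref{coer} and evenness, $\mathcal H\sim\|\zeta\|_{H^{1/2}}^2$. A \emph{local form} is a quantity $(\psi,\zeta)$, where $\psi=O_\infty(1;\Sigma)$ on this interval and $\psi$ is even in $y_2$.

\begin{lem}\label{param}
We have $|m_1|+|m_2|\lesssim N$. There are triples $\ell,\widetilde\ell$ of local forms such that
\[
X'=\ell+O(\sigma^{-1/2}N),\qquad\mathcal H'=\sigma^{-1}X\cdot\widetilde\ell+O(\sigma^{-1}N^2).
\]
\end{lem}

\begin{proof}
For $\psi\in\{\partial_1Q,\psi_0\}$, differentiating $(\psi,\zeta)=0$ gives $(\psi,\cM)=(b\Lambda\psi-L_W\partial_1\psi,\zeta)$. This is a linear system for $(m_1,m_2)$, whose matrix is constant and invertible up to $O_\infty(h)$. Also $\|\beta_jR_j\|_{\Sigma^0}\lesssim|X|/\sigma\le\sigma^{-1/2}N$. So each $m_j$ is a local form plus $O(\sigma^{-1/2}N)$. The claim on $X'$ follows from Lemma \ref{modes} and
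\begin{gather*}
X_1'=(m_1+b\beta_1-\beta_2)/\sigma,\qquad X_2'=m_2,\\
X_3'=\sigma\big[(b\Lambda Q+w\partial_1Q,\zeta)-m_1(Q,\Phi_1)-\beta_1(Q,R_1)-\beta_2(Q,R_2)\big].
\end{gather*}
Next, $[\cD,L_W]=-b|\nabla|-b(Z-1)W$, so $\mathcal H'=-2(L_W\cM,\zeta)+O(\sigma^{-1}N^2)$. Since $L_W\Phi$ and $L_W\Lambda Q+Q$ are $O(1/\sigma)$ in $L^2$,
\[
\mathcal H'=\frac2\sigma\Big[X_3m_2-X_1(\sigma^2L_WR_1,\zeta)-X_2(\sigma L_WR_2,\zeta)\Big]+O(\sigma^{-1}N^2).\qedhere
\]
\end{proof}

\subsection{Virial-type estimates}
The terms with $\ell$ and $\widetilde\ell$ are too large for Gronwall's inequality by a factor $\sigma^{1/2}$. We remove them using dyadic pieces of functionals like the virial functional of Martel and Merle \cite{MM}.

\begin{lem}\label{virial}
Let $J\ge0$ be an integer with $2^J\le\sigma$. There are $c_j(s)\ge0$ with $\sum_jc_j^2\lesssim N^2$ such that every local form can be written as
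\[
(\psi,\zeta)=\sum_{j=0}^JY_j'+O(2^{-J/2}N),\qquad|Y_j|\lesssim2^{j/2}c_j,\qquad|Y_j'|\lesssim2^{-j/2}c_j .
\]
The constants do not depend on $J$.
\end{lem}

\begin{proof}
After subtracting multiples of $\partial_1Q$ and $\psi_0$, we may assume $\psi\perp\{\partial_1Q,\Lambda Q\}$. Then $\psi_1=L_0^{-1}\psi$ satisfies $L\psi_1=\psi$ and $(\psi_1,Q)=-(\psi,\Lambda Q)=0$. Fix $f_0\in C_0^\infty(\R)$ with $\int f_0F\ne0$. Let
\[
\Psi=\int_{y_1}^\infty\psi_1+d(s)f_0(y_2),
\]
with $d(s)$ chosen so that $(\Psi,\Lambda Q)=0$. Also $(\Psi,\partial_1Q)=(\psi_1,Q)=0$. The functions $\partial^\gamma\Psi$ and $Z\Psi$ are bounded in $L^\infty_{y_1}L^2_{y_2}$. Thus
\begin{equation}\label{PsiM}
|(\Psi,\cM)|\lesssim\sigma^{-1/2}N,\qquad\|\cM\|_{\Sigma^0}\lesssim N.
\end{equation}
For $\vartheta=\vartheta(y_1)\in C_0^\infty(\R)$, equation \eqref{zeta} gives
\begin{equation}\label{Yder}
(\vartheta\Psi,\zeta)'=b\big(Z(\vartheta\Psi),\zeta\big)+(\vartheta\psi_1-\Psi\partial_1\vartheta,L_W\zeta)-(\vartheta\Psi,\cM).
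\end{equation}
Let $\vartheta_0=\chi(y_1)$ and $\vartheta_j=\chi(2^{-j}y_1)-\chi(2^{1-j}y_1)$ for $j\ge1$. The supports $I_j\subset\R^2$ of these functions have bounded overlap. Define
\[
Y_j=(\vartheta_j\Psi,\zeta),\qquad
c_j=\|\zeta\|_{L^2(I_j)}+\|(1-\Delta)^{-1}L_W\zeta\|_{L^2(I_j)}+\|\langle y\rangle\cM\|_{L^2(I_j)} .
\]
Then $\sum c_j^2\lesssim N^2$. We have $b\lesssim2^{-j}$ and
\[
\|\vartheta_j\Psi\|+\|Z(\vartheta_j\Psi)\|\lesssim2^{j/2},\qquad\|(1-\Delta)(\vartheta_j\psi_1-\Psi\partial_1\vartheta_j)\|\lesssim2^{-j/2}.
\]
This gives the bounds on $Y_j$ and $Y_j'$.

Finally, take $\vartheta=\sum_{j\le J}\vartheta_j=\chi(2^{-J}y_1)$ in \eqref{Yder}. The first term is $O(2^{-J/2}N)$. By \eqref{PsiM}, so is the third. Up to the same error, the second term is $(\psi_1,L_W\zeta)=(\psi,\zeta)+O(h^{7/8}N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $\delta_1>0$ be small, and choose $J$ with $\delta_1\sigma/2<2^J\le\delta_1\sigma$. Applying Lemma \ref{virial} to $\ell$ and $\widetilde\ell$ gives vectors $Y_j$ and $\widetilde Y_j$. Set
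\[
\overline X=X-\sum_jY_j,\qquad\Gamma=\overline X\cdot\sum_k\widetilde Y_k+\sum_{k<j}Y_j\cdot\widetilde Y_k,\qquad
\mathcal F=\mathcal H+\frac{|\overline X|^2-\Gamma}\sigma .
\]
Then $|X-\overline X|\lesssim(\delta_1\sigma)^{1/2}N$ and $|\Gamma|\lesssim\delta_1^{1/2}\sigma N^2$. We fix $\delta_1$, independently of $\sigma$, so that $\mathcal F\sim N^2$. By Lemmas \ref{param} and \ref{virial}, $|\overline X'|\lesssim\sigma^{-1/2}N$ and
\[
X\cdot\widetilde\ell-\Gamma'=\sum_{j\le k}Y_j\cdot\widetilde Y_k'-\sum_{k<j}Y_j'\cdot\widetilde Y_k-\overline X'\cdot\sum_k\widetilde Y_k+O(N^2).
\]
The two double sums are bounded by $C\sum_{j,k}2^{-|j-k|/2}c_jc_k\lesssim N^2$, and the third term is $O(N^2)$. Hence $|\mathcal F'|\lesssim\mathcal F/\sigma$.

So $N_\sigma$ varies by at most a fixed factor on $[\sigma,2\sigma]$. Since $N_\sigma\sim N_{2\sigma}$, iteration gives $N_s(s)\lesssim(\tau/s)^CN_\tau(\tau)$. We conclude using $s^{-3/2}\|\epsilon(s)\|_{H^{1/2}}\lesssim N_s(s)\lesssim s^{1/2}\|\epsilon(s)\|_{H^{1/2}}$.
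\end{proof}

\subsection{A monotonicity formula for higher derivatives}
The function $U=W+\epsilon$ defines a solution of \eqref{Sh} through \eqref{change} if and only if
\begin{equation}\label{nonlin}
\cD\epsilon=\partial_1L_W\epsilon-\epsilon\partial_1\epsilon-\Xi .
\end{equation}

\begin{lem}\label{high}
Let $k\ge3$ and $s_*\ge s_0$. Let $\epsilon$ be a regular solution of \eqref{nonlin} on $[s_*,n]$, with $\epsilon(n)=0$ and $\|\epsilon(s)\|_{H^3}\le C_1s^{-2k-1}$. There is $K_k$, depending only on $k$ and $C_1$, such that
\[
\|\epsilon(s)\|_{H^k}^2\lesssim_{k,C_1}\|\epsilon(s)\|^2+\int_s^n\tau^{K_k}\big(\|\epsilon(\tau)\|^2+\|\Xi(\tau)\|_{H^k}^2\big)\dd\tau .
\]
\end{lem}

\begin{proof}
With $\varphi$ and $\phi$ as in Lemma \ref{Kato}, let
\[
\mathcal N=\sum_{|\gamma|=k}s^{-2\gamma_2}\int\varphi(\partial^\gamma\epsilon)^2\dd y,\qquad\text{so that}\quad\|\epsilon\|_{\dot H^k}^2\lesssim s^{2k}\mathcal N .
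\]
The function $v=\partial^\gamma\epsilon$ satisfies
\begin{align*}
(\cD+kb)v={}&\partial_1Dv-W\partial_1v-(\gamma_1+1)(\partial_1W)v-\gamma_2(\partial_2W)\,\partial_1^{\gamma_1+1}\partial_2^{\gamma_2-1}\epsilon\\
&-\partial^\gamma(\epsilon\partial_1\epsilon)-\partial^\gamma\Xi+O_{L^2}(\|\epsilon\|_{H^{k-1}}),
\end{align*}
and $(\varphi v,v)'=2(\varphi v,\cD v)+O(\|v\|^2/s)$.

By \eqref{d1w}, $|\partial_1W|\lesssim\phi^2+1/s$. After an integration by parts, the second and third terms on the right contribute $O(\|\phi v\|^2+\|v\|^2/s)$. Lemma \ref{Kato} absorbs $\|\phi v\|^2$. The term with $\partial_2W$ contributes $O(\mathcal N/s)$ to $\mathcal N'$, because of the weights $s^{-2\gamma_2}$. By the standard commutator estimate, the nonlinear term contributes $O(\|\epsilon\|_{W^{1,\infty}}\|\epsilon\|_{\dot H^k}^2)=O(\mathcal N/s)$. Therefore
\[
-\mathcal N'\lesssim\mathcal N/s+s\|\epsilon\|_{H^{k-1/2}}^2+s\|\Xi\|_{H^k}^2 .
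\]
By interpolation, $s\|\epsilon\|_{H^{k-1/2}}^2\lesssim\mathcal N/s+s^{C}\|\epsilon\|^2$ with $C=C(k)$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Proof of blow-up and instability}

\begin{proof}[Proof of Theorem \ref{blowup}]
By density we may assume that $g\in H^\infty$, keeping its $L^2$-norm. Take $b$, $W$ and $u^*$ from Proposition \ref{approx}. For large $n$, let $\epsilon_n$ solve \eqref{nonlin} backward from $\epsilon_n(n)=0$. By uniqueness, it is even in $y_2$.

Suppose that $\|\epsilon_n(s)\|_{H^3}\le\min(s^{-7},C_2s^{-p})$ on $[s_*,n]$, with $p$ large. Duhamel's formula, Proposition \ref{linear} and \eqref{Xi} give $\|\epsilon_n(s)\|\lesssim s^{K+1-2p}$. Lemma \ref{high} with $k=3$ and $C_1=1$ then gives
\begin{equation}\label{boot}
\|\epsilon_n(s)\|_{H^3}\le C(p,C_2)\,s^{K_*-2p}\quad\text{on }[s_*,n],
\end{equation}
where $K_*$ does not depend on $p$, $C_2$, $s_*$ or $n$. First fix a large $p>\max(7,K_*)$ and take $C_2=1$. A continuity argument gives $s_1$, independent of $n$, such that $\epsilon_n$ exists on $[s_1,n]$ and satisfies $\|\epsilon_n\|_{H^3}\le s^{-p}$ there. Iterating \eqref{boot}, and then applying Lemma \ref{high} for each $k$, we obtain
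\begin{equation}\label{epsflat}
\|\epsilon_n(s)\|_{H^k}\le C_{k,p}\,s^{-p}\qquad\text{on }[s_1,n],\text{ for all }k\text{ and }p.
\end{equation}

Define $t$ by \eqref{change}, with $t=0$ at $s=s_1$, and let $\lambda=e^{-r}$. Since $b=(c_*+o(1))\lambda^\theta$, the time $t$ tends to a finite limit $T$, and
\[
T-t=\frac{(1+o(1))\,\lambda^{2-\theta}}{c_*(2-\theta)} .
\]
Since $\theta<1$, we have $\int_0^T\lambda^{-1}\dd t<\infty$, and we normalize $z$ so that $z(t)\to0$.

The solutions $u_n$ corresponding to $W+\epsilon_n$ are bounded in $C^1([0,T'];H^k)$ for all $T'<T$ and $k$. A subsequence converges weakly, and locally uniformly with all spatial derivatives, to a solution $u\in C([0,T);H^\infty)$. It corresponds to $U=Q+w+\epsilon$, where $\epsilon$ satisfies the bounds \eqref{epsflat} on $[s_1,\infty)$. The convergence to $u^*$ and the value of the mass follow from Proposition \ref{approx}.

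Finally, $\|w(r)-e^{-r\Lambda}u^*\|\to0$, so the $L^2$-mass of $\widehat w(r)$ concentrates at the origin. As $w$ is bounded in every $H^k$,
\begin{equation}\label{homog}
\|U(r)-Q\|_{\dot H^m}\to0\quad\text{for all }m>0,\qquad\|U(r)-Q\|\to\|g\| .
\end{equation}
This gives the asymptotics of the Sobolev norms of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
Apply Theorem \ref{blowup} with $\|g\|$ small. By \eqref{homog}, $\|U(r)-Q\|_{H^k}\le2\|g\|$ for some large $r$. Apply \eqref{modul} to $v=U(r)$, and let $u_0=\lambda v(\lambda\cdot+z)$. Then $u_0$ satisfies the orthogonality conditions, and $\|u_0-Q\|_{H^k}\le C_k\|g\|\le\delta$. Its solution is a rescaled translate of $u$, so it blows up in finite time at the stated rate.
\end{proof}

\section{Proof of Theorem \ref{threshold}}\label{S5}

By \eqref{GN}, we may assume $\|u\|=\|Q\|$. Suppose that $\|u(t_n)\|_{H^{1/2}}\to\infty$ for some $t_n\uparrow T$.

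\emph{Step 1: decomposition.} We recall a standard variational fact. If $\|v_n\|=\|Q\|$, $\|v_n\|_{\dot H^{1/2}}=\|Q\|_{\dot H^{1/2}}$ and $E[v_n]\to0$, then $v_n\to Q$ in $H^{1/2}$ up to translations. Indeed, $\|v_n\|_{L^3}$ is bounded below, so any subsequence has a translated subsequence with a weak limit $v\ne0$. The Brezis--Lieb lemma gives $E[v]+E[v_n-v]\to0$. By \eqref{GN}, it follows that $E[v]=0$, $\|v\|=\|Q\|$, and the convergence is strong. By Theorem \ref{propL}, $v$ is a translate of $Q$.

Applied to rescalings of $u(t_n)$, this shows that $u(t_n)\rightharpoonup0$ in $L^2$. Duhamel's formula then yields
\begin{equation}\label{duh}
\widehat u(t,\xi)=\frac{i\xi_1}2\int_t^Te^{i(t-t')\xi_1|\xi|}\,\widehat{u^2}(t',\xi)\dd t' .
\end{equation}
Thus $|\widehat u(t,\xi)|\lesssim(T-t)|\xi|$. By conservation of mass, $\|u(t)\|_{H^{1/2}}\to\infty$ as $t\uparrow T$. So \eqref{modul} applies, after rescaling and translating, for all $t$ near $T$. We write
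\[
u=Q_{\lambda,z}+\eta,\qquad Q_{\lambda,z}=\lambda^{-1}Q\Big(\frac{\cdot-z}\lambda\Big),\qquad\eta=\lambda^{-1}\epsilon\Big(\frac{\cdot-z}\lambda\Big),
\]
where $\lambda,z$ are $C^1$, $\epsilon\perp\{\partial_1Q,\partial_2Q,\psi_0\}$, and $\lambda+\|\epsilon\|_{H^{1/2}}\to0$. Differentiating the orthogonality conditions gives
\begin{equation}\label{mod2}
|\lambda\lambda_t|+|\lambda z_t-(1,0)|\lesssim\|\epsilon\|\to0 .
\end{equation}
The conservation laws give $\lambda E[u]=\frac12(L\epsilon,\epsilon)-\frac16\int\epsilon^3$. By \eqref{coer},
\begin{equation}\label{eta}
\|\eta\|\lesssim\lambda^{1/2},\qquad\|\eta\|_{\dot H^{1/2}}\lesssim1 .
\end{equation}
Moving the origin of time, we assume that all this holds on $[0,T)$, that $|(\lambda^2)_t|\le1$, and that $z_1$ is increasing.

\emph{Step 2: testing against a free wave.} Fix $\xi_*>0$ with $\widehat{Q^2}(0,\xi_*)>0$. Let $\widehat f_0\ge0$ be smooth, even, supported very near $(0,\pm\xi_*)$ and positive at these points. Set $f_\tau=e^{\tau\partial_1|\nabla|}f_0$. At $(0,\pm\xi_*)$, the function $\xi_1|\xi|$ has Hessian determinant $-1$ and a positive $\xi_1$-derivative. Stationary and non-stationary phase give $c>0$ such that
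\begin{equation}\label{disp}
\|f_\tau\|_{L^\infty}\lesssim\langle\tau\rangle^{-1},\qquad|f_\tau(y)|\lesssim\langle\tau\rangle^{-2}\quad\text{if }y_1\sign\tau\ge-c|\tau| .
\end{equation}
For $t_*$ near $T$, let $\mu=\lambda(t_*)$ and $t=t_*+\mu^2\tau$. Define
\[
\psi(t,x)=\mu^{-2}f_\tau\Big(\frac{x-z(t_*)}\mu\Big),\qquad I(t_*)=\int_0^T(u^2(t),\psi(t))\dd t .
\]
Since $\psi$ solves the free equation, $I(t_*)=(\Theta,\psi(0))$ with $\Theta=\int_0^Te^{-t\partial_1|\nabla|}u^2\dd t$. By \eqref{duh}, $|\widehat\Theta|\lesssim\min(1,|\widehat u(0,\xi)|/|\xi_1|)$. Also $|\widehat\psi(0,\xi)|=\widehat f_0(\mu\xi)$. We split at $|\xi_1|=\mu^{4/3}$ and use the Cauchy--Schwarz inequality with $u(0)\in H^{3/2}$. This gives
\begin{equation}\label{Izero}
|I(t_*)|\lesssim\int_{|\xi|\sim1/\mu}|\widehat\Theta|\dd\xi\lesssim\mu^{1/3}+\mu^{-7/6}\mu^{3/2}\to0\quad\text{as }t_*\uparrow T.
\end{equation}

\emph{Step 3: the limit is positive.} Write $u^2-Q_{\lambda,z}^2=\eta v$ with $v=\eta+2Q_{\lambda,z}$. In the pairing of $\eta v$ with $\psi$, one factor must have frequency $\gtrsim1/\mu$. By \eqref{eta},
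\[
|(\eta v,\psi)|\lesssim\mu^{1/2}\big(\|\eta\|_{\dot H^{1/2}}\|v\|+\|\eta\|\|v\|_{\dot H^{1/2}}\big)\|\psi\|_{L^\infty}\lesssim\mu^{1/2}\|\psi\|_{L^\infty}.
\]
By \eqref{disp}, this contributes $O(\mu^{1/2}\log\frac1\mu)$ to $I(t_*)$. The remaining part is
\begin{equation}\label{main}
\int_{-t_*/\mu^2}^{(T-t_*)/\mu^2}\int_{\R^2}Q^2(y)\,f_\tau\Big(\frac{\lambda(t)y+z(t)-z(t_*)}\mu\Big)\dd y\dd\tau .
\end{equation}
By \eqref{mod2}, $\mu^2=o(T-t_*)$. For fixed $\tau$, we also have $\lambda(t)/\mu\to1$ and $(z(t)-z(t_*))/\mu\to(\tau,0)$.

Since $z_1$ is increasing and $\lambda(t)^2\le\mu^2(1+|\tau|)$, the second bound in \eqref{disp} applies unless $|y|\ge c|\tau|(1+|\tau|)^{-1/2}$. By \eqref{decay}, the integral of $Q^2$ over that set is $O(\langle\tau\rangle^{-2})$. So the inner integral in \eqref{main} is $O(\langle\tau\rangle^{-2})$, uniformly in $t_*$. Dominated convergence and \eqref{delta} give
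\[
\lim_{t_*\uparrow T}I(t_*)=\int_\R(Q^2,e^{\tau\partial_1D}f_0)\dd\tau=\frac1{2\pi}\int_\R\frac{\widehat{Q^2}(0,\xi_2)\,\widehat f_0(0,\xi_2)}{1+|\xi_2|}\dd\xi_2>0 .
\]
This contradicts \eqref{Izero}. \qed

\end{document}
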